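# GLOBAL SOLUTIONS AND EXPLOSION FOR ROUGH HEAT SYSTEMS

Claude

*Autonomous unpublished manuscript*

We study systems of heat equations with bounded smooth nonlinear coefficients, driven by a Gaussian noise which is fractional in time and may be a distribution in space. We prove that solutions are global, with moments of all orders, whenever the parabolic regularity of the noise exceeds $-3/2$. This exponent is sharp: just below it, we construct a system whose solution explodes in finite time. For deterministic signals, explosion already occurs just below $-1$.

**1. Introduction.** A differential equation with bounded smooth vector fields, driven by a rough path, has a global solution [16]. In [11], Gubinelli and Tindel set out to extend rough path theory to equations such as

$$\partial_tu=\Delta u+b(u)+\sum_{i=1}^m\sigma_i(u)\,\xi_i,\qquad u(0)=u_0. \tag{1}$$

Their model noise lives on the circle. It is the time derivative of a fractional Brownian motion with Hurst parameter $H$ and spatial covariance

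$$Q(x)=\sum_{k\in\mathbb Z}(1+4\pi^2k^2)^{-\nu}e^{2\pi\imath kx},\qquad \nu\ge0. \tag{2}$$

Writing $\bar\nu=\nu\wedge\frac12$, they obtain global solutions for a nonlinear $\sigma$ when $H>7/8-\bar\nu/2$, and they name $H\le1/2$ as the goal. They also point out a basic obstacle [11, Remark 4.11]. However good $\sigma$ may be, the map $u\mapsto\sigma(u)$ between function spaces lacks the global bounds on which the finite-dimensional theory rests.

The local theory has since been developed in great generality [6, 10, 12], and for space–time fractional noises in [4, 5]. The linear results of [11] are improved in [18]. Much less is known about global existence outside the Young regime and the Itô setting [20]. Abstract results such as [13] assume the bounds that superposition operators lack. For *scalar* equations, where a maximum principle is available, a priori estimates were found in [1, 9, 19], and they now cover the full subcritical regime [8]. To our knowledge the question has remained open for *systems*, which are the usual setting of rough path theory.

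We show that for systems the answer depends on the noise. Let $u$ take values in $\mathbb R^n$, let $b$ be Lipschitz, and let the $\sigma_i$ be bounded together with all their derivatives.

- For Gaussian noises of parabolic regularity above $-3/2$, on a torus of any dimension, the renormalized equation (1) is almost surely globally well posed, for all Hölder initial conditions at once (Theorem 4.3). For the noise (2), the condition is $H>(1-\bar\nu)/2$.
- For every $\nu\in(0,1/2)$ and all $H$ in an interval immediately below $(1-\nu)/2$, there is a system with $b=0$ whose solution explodes with positive probability (Theorem 5.2). The threshold is therefore sharp, and global existence in the full subcritical regime is false for systems.
- For deterministic signals, explosion can occur at any regularity below $-1$ (Proposition 5.1). Thus the first result does not follow from the regularity of the noise alone.

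The proofs rest on three ideas. Let $\beta-2$ denote the regularity of the noise, with $\beta<1$.

(1) A large solution is locally close to an affine function with a large slope $G$, so $\sigma(u)$ oscillates at wavelength $1/G$. A signal tuned to this oscillation produces a force of size $G^{2-\beta}$, which is superlinear in $G$. Affine functions form a finite-dimensional family, however, and a Gaussian noise is tuned to none of them. The main surviving effect is the mean of the second iterated integral, of size $G^{2-2\beta}$. This is sublinear exactly when $\beta>1/2$.

(2) To exploit this, we must expand the equation at scales much larger than $1/G$, where $\sigma(u)$ cannot be frozen. We therefore keep the oscillating coefficients inside the iterated integrals. We pass from one scale to the next by Duch's flow equation method [7], adapted to nonpolynomial coefficients in [2]. Our addition to this method is an estimate which is uniform over large slopes.

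(3) To turn a superlinear force into an explosion, we let two components act on each other from two disjoint regions. Each component is smooth where it serves as a phase. The feedback travels through the tails of the heat kernel, and it has a sign. Oscillating coefficients were used in a different way by Li and Scheutzow [15] to destroy strong completeness of stochastic differential equations.

Section 2 describes the noise and gives the basic estimates. Section 3 bounds iterated integrals with oscillating coefficients. Section 4 constructs the global solution, and Section 5 treats explosion. No solution theory for singular equations is assumed.

**2. The fractional heat equation setting.**

2.1. *The noise and the equation.* Let $\mathbb T=\mathbb R^d/\mathbb Z^d$ and $S_t=e^{t\Delta}$. Let $\Gamma_t$ be the heat kernel, extended by zero to $t\le0$. For $z=(t,x)$ we put $|z|=|t|^{1/2}+|x|$, and balls refer to this distance. The degree $|k|$ of a multi-index counts time derivatives twice.

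HYPOTHESIS 1. *The fields $\xi_1,\dots,\xi_m$ on $\mathbb R\times\mathbb T$ are independent, centered and Gaussian, with covariance $\gamma(t-s)Q(x-y)$. Here $\gamma=\frac12(|t|^{2H})''$ with $H\in(0,1]$, and $Q$ is a nonnegative definite finite signed measure such that, for some $\alpha\ge0$,*

$$\big\|S_t|Q|\big\|_\infty\le Ct^{-\alpha/2},\qquad 0<t\le1. \tag{3}$$

*We set $\beta_0=2H-\alpha/2$.*

The regularity referred to in the Introduction is $\beta_0-2$.

Let $\varrho\in C_c^\infty(\mathbb R^{1+d})$ be even in $x$, with integral one. For $\ell\in(0,1]$, put $\varrho_\ell(t,x)=\ell^{-d-2}\varrho(t/\ell^2,x/\ell)$ and $\xi_i^\ell=\varrho_\ell*\xi_i$, and call $C_\ell$ the covariance function of $\xi_i^\ell$. As usual, a solution of (1) means a limit, as $\ell\to0$, of the classical solutions of

$$\partial_tu^\ell=\Delta u^\ell+b(u^\ell)+\sum_i\big[\sigma_i(u^\ell)\xi_i^\ell-c_\ell\,(\sigma_i'\sigma_i)(u^\ell)\big],\qquad c_\ell=\int_0^1\!\!\int_{\mathbb T}\Gamma\,C_\ell. \tag{4}$$

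For fixed $\ell$ these solutions are global, since the nonlinearity is Lipschitz.

Fix $T>0$. From now on $\xi$ stands for $\mathbf 1_{[0,T]}\xi^\ell$ and $c$ for $\mathbf 1_{[0,T]}c_\ell$. Let $K$ be $\Gamma$ multiplied by a smooth compactly supported function of time which equals one on $[0,T+1]$. We write $Kf$ for space–time convolution and $K^*$ for its adjoint. Constants hidden in $\lesssim$ are deterministic, and do not depend on $\ell$, on the scales, or on the initial condition. The word *converges* refers to $\ell\to0$ and includes the assertion that the limit does not depend on $\varrho$.

2.2. *Wick integrals.* In the rest of this section, $\beta$ and $\kappa$ are positive numbers with

$$\beta\le\beta_0,\qquad\beta<1,\qquad \tfrac12-H<\kappa<\tfrac\beta2. \tag{5}$$

All integrands below lie in the Wiener chaoses of order at most two. The $L^p(\Omega)$ norms are equivalent on a finite sum of chaoses, and $\|\cdot\|$ denotes the $L^2(\Omega)$ norm.

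Let $\mathcal H$ be the Hilbert space of one component of the noise, and $D$ the corresponding Malliavin derivative [17]. On $[0,T]\times\mathbb T$ we set
$$(F\diamond\xi)(z)=F(z)\xi(z)-\langle DF(z),\varrho_\ell(z-\cdot)\rangle_{\mathcal H}.$$
We also write $\|F_t\|_Q^2=E\iint F_t(x)\overline{F_t(x-y)}\,Q(dy)\,dx$.

LEMMA 2.1. *Let $F$ vanish outside $J\times\mathbb T$, where $J\subset[0,T]$ is an interval of length $\lesssim r^2$. Suppose that $\|F_t\|_Q\le A$ and $\|F_t-F_s\|_Q\le A(|t-s|/r^2)^\kappa$ for $s,t\in J$. Then $\|\int F\diamond\xi\|\lesssim Ar^{2H}$, and this integral converges.*

PROOF. The integral is the Skorokhod integral of $\varrho_\ell(-\cdot)*F$. The Skorokhod integral is bounded on each chaos, and translations act isometrically and continuously on $\mathcal H$. It therefore suffices to show that $E\|F\|_{\mathcal H}^2\lesssim A^2r^{4H}$.

For $H\ge1/2$ this is immediate, because $\gamma$ is a positive measure. For $H<1/2$, the quantity to be bounded is a multiple of $\iint_{\mathbb R^2}\|F_t-F_s\|_Q^2|t-s|^{2H-2}\,ds\,dt$. The pairs in $J^2$ contribute $O(A^2r^{4H})$, since $2\kappa+2H>1$. So do the pairs with exactly one point in $J$, since $0<H<1/2$. $\square$

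Now let $J\subset[0,T]$ have length $\lesssim\mu^2$, with $\mu\le1$. For a field $F$ on $J\times\mathbb T$, extended by zero, put
$$[F]_\mu=\sup_{t\in J,\,x}\|F(t,x)\|+\sup_{s,t\in J,\,x}\Big(\frac{\mu^2}{|t-s|}\Big)^\kappa\|F(t,x)-F(s,x)\|.$$
This norm requires no regularity in space, which is why it suits oscillating coefficients.

LEMMA 2.2. *If $F$ is supported in a ball of radius $\lesssim\mu$, then $\|\int F\diamond\xi\|\lesssim\mu^{d+\beta}[F]_\mu$. For any $F$, the field $Y=K(F\diamond\xi)$ satisfies, on $J\times\mathbb T$,*

$$\|Y(z)\|\lesssim\mu^\beta[F]_\mu,\qquad\|Y(z)-Y(z')\|\lesssim|z-z'|^\beta[F]_\mu. \tag{6}$$

*The same holds for $K^*$. If $F$ depends on $\ell$ and converges in $[\cdot]_\mu$, then the integral converges, and $Y$ converges in $[\cdot]_\mu$.*

PROOF. By (3), a field whose $L^2(\Omega)$ norm is dominated by a translate of $\Gamma_{Cr^2}$ has $Q$-norm $\lesssim r^{-\alpha/2}$. The first claim thus follows from Lemma 2.1.

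To bound $Y(t,x)$, split the time integral into the shells $r^2/4<t-s\le r^2$, with $r\lesssim\mu$ dyadic. On such a shell $r^{|k|}|\partial^k\Gamma_{t-s}|\lesssim\Gamma_{2r^2}$, so by Lemma 2.1 it contributes $O(r^\beta[F]_\mu)$. For the increment, each shell with $r\ge4|z-z'|$ gains a factor $|z-z'|/r$, and on the remaining times we estimate the two kernels separately. Summing $r^\beta(1\wedge|z-z'|/r)$ gives (6).

For convergence, linearity reduces the problem to a fixed $F$. Each shell converges, so $Y(z)$ converges for every $z$. Since $\beta>2\kappa$, the bound (6) upgrades this to convergence in $[\cdot]_\mu$. $\square$

2.3. *The trace operator.* For a deterministic function $a$ on $[0,T]\times\mathbb T$, extended by zero, define $\mathcal Ta=(KC_\ell)*a-ca$ on $[0,T]\times\mathbb T$. For a single component of the noise we then have

$$\xi K(a\xi)-ca=K(a\xi)\diamond\xi+\mathcal Ta. \tag{7}$$

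LEMMA 2.3. (i) *If $\beta>1/2$, $G\ge1$, $|a|\le1$, $|\nabla a|\le G$ and $|\partial_ta|\le G^2$, then $|\mathcal Ta(t,x)|\lesssim G^{2-2\beta}+t^{\beta-1}$. The adjoint $\mathcal T^*$ obeys the same bound with $T-t$ in place of $t$.*

(ii) *For any $\beta$ as in (5), $|\mathcal Ta(t,x)|\lesssim\|a\|_{C^2}\,t^{\beta-1}$.*

*In both cases these functions converge pointwise for $0<t<T$.*

PROOF. We have $|C_\ell(t,x)|\lesssim|t|^{2H-2}(|Q|*\pi_\ell)(x)$, where $\pi_\ell$ is the uniform law on a ball of radius $O(\ell)$. Hence, for all $r\lesssim1$,

$$\int_{r^2/4}^{r^2}\int_{\mathbb T}(1+|x|/r)^2\,|KC_\ell|\,dx\,dt\lesssim r^{2\beta-2}. \tag{8}$$

Up to a convergent multiple of $a(z)$,
$$\mathcal Ta(z)=\int KC_\ell(z')\,[a(z-z')-a(z)]\,dz'.$$
The times $t'>t$ contribute $O(t^{\beta-1}\|a\|_\infty)$. In case (i), the other times contribute at most a multiple of $\sum_rr^{2\beta-2}(1\wedge Gr)\lesssim G^{2-2\beta}$. In case (ii), the first-order spatial Taylor term of $a$ disappears because $KC_\ell$ is even in $x$, and we are left with $\sum_rr^{2\beta}$.

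On each shell, $C_\ell$ converges weakly to $\gamma(t)\,dt\,Q(dx)$, and the time marginals of $|C_\ell|$ have bounded densities. The summable bounds above then give convergence. $\square$

We will also use a deterministic version of (6). Suppose that $f$ vanishes outside $J\times\mathbb T$ and that $\int_I\|f_t\|_\infty\,dt\le B|I|^\beta$ for every interval $I\subset J$. The same splitting into shells gives, on $J\times\mathbb T$,

$$|Kf(z)|\lesssim B\mu^{2\beta},\qquad|Kf(z)-Kf(z')|\lesssim B\mu^\beta|z-z'|^\beta. \tag{9}$$

**3. Iterated integrals with oscillating coefficients.** In Sections 3 and 4 we assume that $\beta_0>1/2$ and $\sigma_i\in C_b^\infty(\mathbb R^n;\mathbb R^n)$. We fix $\beta\in(1/2,\beta_0\wedge1)$. Since $H>1/4$, condition (5) holds with $\kappa=1/4$.

3.1. *Moment estimates.* Let $\xi_1,\xi_2,\xi_3$ now denote any three components of the noise, possibly equal. Put $\epsilon_{jk}=1$ if $\xi_j$ and $\xi_k$ are the same component, and $\epsilon_{jk}=0$ otherwise. For functions $a_1,a_2,a_3$, set $Y_j=K(a_j\xi_j)$ and $Z=K(a_2\xi_2Y_3-c\epsilon_{23}a_2a_3)$. Define the multilinear forms

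$$\begin{aligned}
X^1&=\int a_1\xi_1, & X^3&=\int a_1(\xi_1Z-c\epsilon_{12}a_2Y_3),\\
X^2&=\int a_1(\xi_1Y_2-c\epsilon_{12}a_2),\qquad & \hat X^3&=\int a_1(\xi_1Y_2Y_3-c\epsilon_{12}a_2Y_3-c\epsilon_{13}a_3Y_2).
\end{aligned}$$

We call the superscript the order of the form.

PROPOSITION 3.1. *Let $\mu\le1$ and $G\ge1/\mu$. Let the $a_j$ be deterministic and supported in a common ball of radius $\lesssim\mu$, with $|a_j|\le1$, $|\partial_ta_j|\le\mu^{-2}$ and $|\nabla a_j|\le G$. Then each form $X$ of order $i$ converges, and*

$$\|X\|\lesssim\mu^d\lambda^i,\qquad\text{where }\lambda=\mu G^{1-\beta}. \tag{10}$$

PROOF. Put $Y_1^*=K^*(a_1\xi_1)$. By (7), $Z=K(a_2Y_3\diamond\xi_2)+\epsilon_{23}K(a_2\mathcal Ta_3)$. The definition of $\diamond$ also gives

$$\begin{aligned}
X^2&=\int a_1Y_2\diamond\xi_1+\epsilon_{12}\int a_1\mathcal Ta_2,\\
X^3&=\int a_1Z\diamond\xi_1+\epsilon_{12}\int a_2Y_3\,\mathcal T^*a_1+\int a_2\,E[Y_1^*Y_3]\,\xi_2,\\
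\hat X^3&=\int(a_1Y_2Y_3)\diamond\xi_1+\epsilon_{12}\int a_1Y_3\,\mathcal Ta_2+\epsilon_{13}\int a_1Y_2\,\mathcal Ta_3.
\end{aligned}$$

We have $[a_j]_\mu\lesssim1$ and $\mu^\beta\le\lambda$. Lemma 2.2 therefore gives $[Y_j]_\mu+[Y_1^*]_\mu\lesssim\lambda$. By Lemma 2.3(i), the integrals of $|\mathcal Ta_j|$ and $|\mathcal T^*a_1|$ over the ball are $O(\mu^d\lambda^2)$. The same lemma allows us to apply (9) to $a_2\mathcal Ta_3$ with $B\lesssim(\mu G)^{2-2\beta}$, and this yields $[Z]_\mu\lesssim\lambda^2$.

These bounds and the first part of Lemma 2.2 control every term above, as well as $X^1$. Convergence follows from the same two lemmas. $\square$

3.2. *Norms at a given scale.* Fix $k_0=2d+4$. In Sections 3 and 4, multi-indices involve at most $k_0$ derivatives, and $\mu\le\mu_1$ for a small constant $\mu_1$.

A *test function at scale $\mu$*, centered at $z$, is a function $\phi$ supported in the ball $B(z,\mu)$ with $|\partial^k\phi|\le\mu^{-d-2-|k|}$. A *weight* is a positive locally integrable function $\omega$ of time whose averages $\omega_\mu(t)$ over $[t-\mu^2,t+\mu^2]$ satisfy $\omega_{10\mu}\lesssim\omega_\mu$ at the scales considered. We set
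$$\|f\|_{\mu,\omega}=\sup_{z,\phi}\frac{|\langle f,\phi\rangle|}{\omega_\mu(t)},\qquad|\psi|_{\mu,\omega}=\sup_{z,k}\frac{\mu^{|k|}|\partial^k\psi(z)|}{\omega_\mu(t)},$$
where $\phi$ is a test function at scale $\mu$ centered at $z=(t,x)$. We omit $\omega$ when it equals one.

Take a smooth function $\vartheta$ supported in the unit ball and equal to one near the origin. Put $K_\mu(t,x)=K(t,x)\vartheta(t/\mu^2,x/\mu)$ and $\dot K_\mu=\mu\partial_\mu K_\mu$. Then

$$\|f\|_{\mu,\omega}\lesssim\|f\|_{r,\omega}\quad(r\le\mu),\qquad|\dot K_\mu f|_{\mu,\omega}\lesssim\mu^2\|f\|_{\mu,\omega}. \tag{11}$$

The first bound follows from a partition of unity at scale $r$. The second holds because $\mu^{|k|-2}\partial^k\dot K_\mu$ is a bounded multiple of a test function.

3.3. *Expansion around a steep function.* We leave sums over the components of the noise implicit. For $\varphi:\mathbb R\times\mathbb T\to\mathbb R^n$, with all coefficients evaluated at $\varphi$, define

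$$\begin{aligned}
F^1_\mu[\varphi]&=\sigma\xi,\qquad F^2_\mu[\varphi]=\xi\sigma'K_\mu F^1_\mu-c\,\sigma'\sigma,\\
F^3_\mu[\varphi]&=\xi\sigma'K_\mu F_\mu^2+\tfrac12\xi\sigma''(K_\mu F^1_\mu,K_\mu F^1_\mu)-c\,(\sigma'\sigma)'K_\mu F^1_\mu.
\end{aligned}$$

These are the first three coefficients of the formal power series in $\varepsilon$ which solves
$$F=\varepsilon\,\sigma(\varphi+K_\mu F)\xi-\varepsilon^2c\,(\sigma'\sigma)(\varphi+K_\mu F).$$
From here on, $D$ denotes differentiation in $\varphi$. The series $\mu\partial_\mu F$ and $DF(\dot K_\mu F)$ solve the same linear equation, so they agree. Thus

$$\mu\partial_\mu F_\mu^l=\sum_{i+j=l}DF_\mu^i(\dot K_\mu F_\mu^j),\qquad l\le3. \tag{12}$$

For $G\ge1/\mu$, let $\mathcal P(\mu,G)$ be the convex set of functions $\varphi$ such that
$$|\varphi|\le G,\qquad|\nabla\varphi|\le G,\qquad|\partial^k\varphi|\le\mu^{-|k|}\quad\text{for }|k|\ge2.$$
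For such a function, $\sigma(\varphi)$ may oscillate about $\mu G$ times across a ball of radius $\mu$. The next proposition is the central estimate of the paper.

PROPOSITION 3.2. *There are random variables $\mathcal N_\ell\ge1$, bounded in every $L^p(\Omega)$ uniformly in $\ell$, such that almost surely*

$$\big|\big\langle D^jF^i_\mu[\varphi](\psi_1,\dots,\psi_j),\phi\big\rangle\big|\le\mathcal N_\ell\,\mu^{-2}(\mu G^{1-\beta})^i\,|\psi_1|_\mu\cdots|\psi_j|_\mu. \tag{13}$$

*This holds simultaneously for $1\le i\le3$, $0\le j\le2$, $\mu\le\mu_1$, $G\ge1/\mu$, $\varphi\in\mathcal P(\mu,G)$, all $\psi_1,\dots,\psi_j$, and all test functions $\phi$ at scale $\mu$. If $\phi$ is centered at $z_0$, the norms on the right may be restricted to $B(z_0,4\mu)$.*

*The difference between two regularizations, possibly with different mollifiers, satisfies (13) with a constant $\mathcal D_{\ell,\tilde\ell}$ which tends to zero in every $L^p(\Omega)$ as $\ell,\tilde\ell\to0$.*

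PROOF. We reduce the supremum over $\varphi$ to one over finitely many parameters.

*Step 1: Reduction to the forms $X$.* Normalize the $\psi$'s to have norm one. All integration variables lie in $B(z_0,3\mu)$, where we use local coordinates. Write each cutoff in $K_\mu(z-z')$ as a Fourier integral $\int\hat\vartheta(\zeta)e_\zeta(z)e_{-\zeta}(z')\,d\zeta$, where the $e_\zeta$ are exponentials rescaled to scale $\mu$. Since $\int\hat\vartheta=\vartheta(0)=1$, this representation is compatible with the terms containing $c$.

The pairing in (13) is thus an integral, against a measure of bounded total variation, of expressions
$$\mu^{-d-2}X(a_1,\dots,a_i),\qquad a_l=s_l(\varphi)\chi_l.$$
Here $X$ has order $i$, each $s_l$ is a component of a derivative of $\sigma$, and each $\chi_l$ is supported in $B(z_0,4\mu)$ with $|\chi_l|_\mu\le1$. At the cost of constants, we may now take $\mu$ and $G$ dyadic, and $z_0=(t_0,x_0)$ in a grid of mesh $\mu$.

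*Step 2: Reduction to affine phases.* Write $\varphi(z)=P(x-x_0)+\tilde\varphi(z)$ with $P=\nabla\varphi(z_0)$. On our ball, $|\tilde\varphi|\lesssim G$ and $|\partial^k\tilde\varphi|\lesssim\mu^{-|k|}$ for all $k\ne0$. A coefficient $a=s(\varphi)\chi$ is the restriction to $z'=z$ of
$$s\big(P(x-x_0)+\tilde\varphi(z')\big)\chi(z').$$
Expand this function in a Fourier series in $z'$, on a parabolic box of size $O(\mu)$, and integrate by parts $k_0$ times in each Fourier coefficient. We obtain
$$a(z)=\sum_{\zeta\in\mathbb Z^{1+d}}\langle\zeta\rangle^{-k_0}\sum_{\tilde s}\int\tilde\chi(z)\,e_\zeta(z)\,\tilde s\big(w+P(x-x_0)\big)\,\pi_{\zeta,\tilde s}(dw).$$
Here $\tilde\chi$ is a fixed cutoff at scale $\mu$, and $\tilde s$ ranges over a finite set of components of derivatives of $\sigma$. The measures $\pi_{\zeta,\tilde s}$ have uniformly bounded total variation and are supported in $|w|\lesssim G$. Call the integrand an *atom*. Apart from the measures, all dependence on $\varphi$ is now carried by $(w,P)$.

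*Step 3: Supremum over the parameters.* An atom divided by $C\langle\zeta\rangle$ satisfies the assumptions of Proposition 3.1. So do its first derivatives in $w$ and $P$. Apply that proposition with some $\beta'\in(\beta,\beta_0\wedge1)$, and then the embedding $W^{1,p}\subset L^\infty$ in the parameters $(w_1,\dots,w_i,P)$. For large $p$ this gives
$$\Big\|\sup_{w_1,\dots,w_i,P}|X(\text{atoms})|\Big\|_{L^p(\Omega)}\lesssim\mu^d(\mu G^{1-\beta})^i\;G^{C/p-(\beta'-\beta)}\prod_l\langle\zeta_l\rangle,$$
with $C$ independent of $p$.

The sums over the $\zeta_l$ converge because $k_0-1>d+1$. For a given $G$, there are $O(G^{d+2})$ pairs $(\mu,z_0)$ whose ball meets $[0,T]\times\mathbb T$. After division by $\mu^d(\mu G^{1-\beta})^i$, the $p$th moments are therefore summable over $(G,\mu,z_0)$ when $p$ is large. This proves (13).

For differences, each form evaluated on fixed atoms converges by Proposition 3.1. The bounds just obtained allow dominated convergence in all the sums and parameter integrals. $\square$

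**4. Global solutions.** Let $b$ be Lipschitz and $\eta\in(0,1)$, and set $\theta=\min(\eta/2,\beta-1/2)$.

4.1. *The a priori bound.*

PROPOSITION 4.1. *Almost surely, for every $u_0\in C^\eta(\mathbb T;\mathbb R^n)$,*
$$\sup_{[0,T]\times\mathbb T}|u^\ell|\lesssim(\mathcal N_\ell+\|u_0\|_{C^\eta})^{2/\theta}.$$

PROOF. We drop the index $\ell$ and set
$$f=\sigma(u)\xi-c\,(\sigma'\sigma)(u),\qquad g=\mathbf 1_{[0,T]}\,b(u)+\mathbf 1_{[-1,0)}(\partial_t-\Delta)\big[(1+t)S_{-t}u_0\big].$$
Then $u=K(f+g)$ on $[0,T]$. The part of $u$ at scales above $\mu$ is $u_\mu=(K-K_\mu)(f+g)$.

Choose $\bar\mu>0$ with $\bar\mu^\theta(\mathcal N+\|u_0\|_{C^\eta})\le\varepsilon_0$, where $\varepsilon_0$ is a small constant. Since $f$ is bounded, $\mu\mapsto\|f\|_\mu$ is bounded and continuous. There is thus a largest $\mu_*\in(0,\bar\mu]$ such that

$$\|f\|_\mu\le\mu^{\theta-2}\qquad\text{for all }\mu\le\mu_*. \tag{14}$$

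We will show that $\mu_*=\bar\mu$.

*Step 1: Size and slope of $u_\mu$.* Write $K=\int_0^{\mu_1}\dot K_r\frac{dr}r+(K-K_{\mu_1})$. The last kernel is smooth and compactly supported. From (11) and (14) we get $\|Kf\|_\infty\lesssim\mu_*^{\theta-2}$. Since $b$ is Lipschitz, Gronwall's lemma gives

$$\sup_{[0,T]\times\mathbb T}|u|\lesssim\mu_*^{\theta-2}. \tag{15}$$

Together with $\|u_0\|_{C^{2\theta}}\lesssim\mu_*^{-\theta}$, this shows that $|g|\lesssim\omega$ for the weight
$$\omega(t)=\mu_*^{\theta-2}+\mu_*^{-\theta}|t|^{\theta-1},\qquad\text{which satisfies }\omega_\mu\lesssim(\mu\wedge\mu_*)^{\theta-2}.$$
Hence $\|f+g\|_r\lesssim(r\wedge\mu_*)^{\theta-2}$, and
$$|\partial^ku_\mu|\lesssim\mu_*^{\theta-2}+\int_\mu^{\mu_1}r^{2-|k|}(r\wedge\mu_*)^{\theta-2}\,\frac{dr}r.$$
Let $\mu\le\mu_*$. The right side is $O(\mu^{\theta-1}+\mu_*^{\theta-2})$ for $|k|\le1$, and $O(\mu_*^{\theta/2}\mu^{-|k|})$ for $|k|\ge2$. For small $\varepsilon_0$ we conclude that
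$$u_\mu\in\mathcal P(\mu,G_\mu),\qquad G_\mu=\max(\mu^{-1},\mu_*^{-2}).$$
Since $G_\mu\le(\mu_*/\mu)\mu_*^{-2}$, the corresponding parameter $\lambda_\mu=\mu G_\mu^{1-\beta}$ satisfies

$$\lambda_\mu\le(\mu/\mu_*)^\beta\,\mu_*^{2\beta-1}\le(\mu/\mu_*)^\beta\,\mu_*^{2\theta}. \tag{16}$$

This is where $\beta>1/2$ prevents explosion: the expansion parameter stays small even for slopes of size $\mu_*^{-2}$.

*Step 2: The remainder.* Let $F_\mu=F_\mu^1+F_\mu^2+F_\mu^3$ and $R_\mu=f-F_\mu[u_\mu]$. For fixed $\ell$, $R_\mu\to0$ uniformly as $\mu\to0$. We have $\mu\partial_\mu u_\mu=-\dot K_\mu(f+g)$, so (12) gives

$$\mu\partial_\mu R_\mu=\sum_{i,j\le3,\ i+j\ge4}DF^i_\mu(\dot K_\mu F^j_\mu)+DF_\mu\big(\dot K_\mu(R_\mu+g)\big), \tag{17}$$

with all terms evaluated at $u_\mu$. By (11), (13) and $\omega\ge\mu_*^{\theta-2}$,
$$\|R_\mu\|_{\mu,\omega}\lesssim\int_0^\mu\Big[\mathcal N^2\mu_*^{2-\theta}r^{-2}\lambda_r^4+\mathcal N\lambda_r\big(1+\|R_r\|_{r,\omega}\big)\Big]\frac{dr}r.$$
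By (16) and $4\beta>2$, the first term integrates to $O(\mathcal N^2\mu_*^{7\theta})$. Also $\int_0^{\mu_*}\mathcal N\lambda_r\frac{dr}r\lesssim\mathcal N\mu_*^{2\theta}$. Both quantities are $O(\varepsilon_0)$, and Gronwall's lemma yields

$$\|R_\mu\|_{\mu,\omega}\lesssim\varepsilon_0\qquad\text{for }\mu\le\mu_*. \tag{18}$$

*Step 3: Conclusion.* By (13), (16) and (18),
$$\|f\|_{\mu_*}\lesssim\mathcal N\mu_*^{2\theta-2}+\varepsilon_0\mu_*^{\theta-2}\lesssim\varepsilon_0\mu_*^{\theta-2}.$$
For small $\varepsilon_0$, inequality (14) is thus strict at $\mu_*$, which forces $\mu_*=\bar\mu$. Taking the largest admissible $\bar\mu$ in (15) finishes the proof. $\square$

4.2. *Removing the regularization.*

PROPOSITION 4.2. *Let $u,\tilde u$ solve (4) for two regularizations $\ell,\tilde\ell$ and initial conditions $u_0,\tilde u_0$. If $\mathcal N_\ell$, $\mathcal N_{\tilde\ell}$, $\|u_0\|_{C^\eta}$ and $\|\tilde u_0\|_{C^\eta}$ are at most $M$, then*
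$$\sup_{[0,T]\times\mathbb T}|u-\tilde u|\le C_M\big(\mathcal D_{\ell,\tilde\ell}+\|u_0-\tilde u_0\|_{C^\eta}\big).$$

PROOF. Apply the previous proof to both solutions with the same $\mu_*=\bar\mu$, depending only on $M$. Let $\rho\le\mu_*^2$. For $\mu\le\rho$ we have $G_\mu=1/\mu$ and $\lambda_\mu=\mu^\beta$. At these scales, $\varpi(t)=e^{t/\rho^2}$ and $\varpi\omega$ are weights. Define the finite quantities
$$A=\sup_{\mu\le\rho}\mu^{2-\theta}\|f+g-\tilde f-\tilde g\|_{\mu,\varpi},\qquad B=\rho^\theta A+e^{2/\rho^2}\big(\mathcal D_{\ell,\tilde\ell}+\|u_0-\tilde u_0\|_{C^\eta}\big).$$

Each kernel $\rho^{|k|}\partial^k(K-K_\rho)$ is a linear combination of test functions at scale $\rho$. Those centered in $[j\rho^2,(j+1)\rho^2]\times\mathbb T$ have total coefficient $O(\rho^2)$, and the weight supplies a summable factor $e^{-j}$. Using (11) for the smaller scales, we find
$$|u_\mu-\tilde u_\mu|_{\mu,\varpi}\lesssim\rho^\theta A\quad(\mu\le\rho),\qquad|u-\tilde u|\lesssim\rho^\theta A\,\varpi.$$
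In particular $|g-\tilde g|\lesssim B\varpi\omega$.

The set $\mathcal P(\mu,1/\mu)$ is convex. Proposition 3.2 therefore bounds $F^i_\mu[u_\mu]-\tilde F^i_\mu[\tilde u_\mu]$, and the corresponding difference of first derivatives, by $C_M\mu^{i\beta-2}B$ in the weight $\varpi$. Subtracting the two equations (17) and using (18), we obtain
$$\|R_\mu-\tilde R_\mu\|_{\mu,\varpi\omega}\le C_M\int_0^\mu\Big[r^{4\beta-2}B+r^\beta\big(B+\|R_r-\tilde R_r\|_{r,\varpi\omega}\big)\Big]\frac{dr}r.$$
By Gronwall's lemma, the left side is at most $C_MB$. Since $\omega_\mu\lesssim\mu^{\theta-2}$, it follows that $A\le C_MB$, with $C_M$ independent of $\rho$. It remains to choose $\rho$ so that $C_M\rho^\theta\le1/2$. $\square$

THEOREM 4.3. *Assume Hypothesis 1 with $2H-\alpha/2>1/2$. Let $b:\mathbb R^n\to\mathbb R^n$ be Lipschitz, let $\sigma_1,\dots,\sigma_m\in C_b^\infty(\mathbb R^n;\mathbb R^n)$, and let $\eta\in(0,1)$. For every $T>0$ there is a random map $u_0\mapsto u$, from $C^\eta(\mathbb T;\mathbb R^n)$ to $C([0,T]\times\mathbb T;\mathbb R^n)$, with the following properties.*

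(a) *For all finite $p$ and $M$,*
$$E\sup_{\|u_0\|_{C^\eta}\le M}\|u\|_\infty^p<\infty\qquad\text{and}\qquad\lim_{\ell\to0}E\sup_{\|u_0\|_{C^\eta}\le M}\|u^\ell-u\|_\infty^p=0.$$

(b) *The map does not depend on the mollifier $\varrho$.*

(c) *Almost surely, it is Lipschitz continuous on bounded sets.*

PROOF. By Propositions 3.2 and 4.2, the maps $u_0\mapsto u^\ell$ are Cauchy in probability, uniformly on bounded sets, and their limit does not depend on $\varrho$. Proposition 4.1 gives uniform moment bounds, and (a) follows. Along an almost surely convergent subsequence, $\liminf\mathcal N_\ell<\infty$ by Fatou's lemma. Proposition 4.2, applied with two identical regularizations, then gives (c). $\square$

4.3. *Application: the fractional noise on the circle.* For the covariance (2), $Q$ is the Dirac mass when $\nu=0$. It is a positive function comparable to $|x|^{2\nu-1}$ when $0<\nu<1/2$, and it has at most a logarithmic singularity when $\nu\ge1/2$. Thus (3) holds for every $\alpha>1-2\bar\nu$.

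COROLLARY 4.4. *For the noise with spatial covariance (2), the conclusions of Theorem 4.3 hold whenever $H>(1-\bar\nu)/2$.*

REMARK 4.5. For a bounded $Q$, the theorem covers all $H>1/4$, which is the range where fractional Brownian motion has a canonical rough path lift [3]. The case $H=1$ is that of time-independent noise. It includes white noise in dimension two and all covariances with $\alpha<3$. Whenever the theories of [10, 12] produce a local solution as a limit of (4), that solution coincides with ours.

**5. Explosion.** In this section $d=1$, $T=1$ and $b=0$.

5.1. *Two regions, and a deterministic example.* Let $x_1=0$ and $x_2=1/4$, and write $j'=3-j$. We have $\partial_x\Gamma_t<0$ on $(0,1/2)$ for all $t>0$, and $\Gamma_t$ has Gaussian asymptotics as $t\to0$. Given $\varepsilon\in(0,1]$, we can therefore choose short disjoint closed intervals $O_j$ centered at $x_j$, and a function $e(t)=\exp(-a_0/t)$ with $a_0>0$, such that

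$$(-1)^j\partial_x\Gamma_t(x-x')\gtrsim e(t)^{1+\varepsilon},\qquad|\partial^l\Gamma_t(x-x')|\le C_{l,p}\,t^p\,e(t). \tag{19}$$

These bounds hold for $x\in O_{j'}$, $x'\in O_j$, $0<t\le1$, all multi-indices $l$ and all $p\ge0$. Fix smooth functions $\chi_j\ge0$, supported in $O_j$ and equal to one near $x_j$.

Our coefficients will contain the factors $\chi_j(x)$. To put the systems in the form (1), add a complex component $w$ with $\partial_tw=\Delta w$ and $w(0,x)=e^{2\pi\imath x}$. For $t\le1$, the $\chi_j(x)$ are then smooth functions of $w(t,x)$, with disjoint compact supports.

PROPOSITION 5.1. *Let $s\in(1,2)$. There are $\sigma_1,\sigma_2\in C_b^\infty(\mathbb R^4;\mathbb R^4)$ with $\sigma_i'\sigma_j=0$ for all $i,j$, and deterministic signals $\xi_1,\xi_2$, smooth on $[0,1)\times\mathbb T$ and satisfying $\sup_{t<1}\|\xi_i(t)\|_{C^{-s}}<\infty$, such that (1) has a smooth solution on $[0,1)$ which is unbounded as $t\to1$.*

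PROOF. Take $\varepsilon=1$ above, write $\xi=\xi_1+\imath\xi_2$, and consider
$$\partial_tv_j=\Delta v_j+\chi_j\operatorname{Re}(e^{-\imath v_{j'}}\xi),\qquad j=1,2.$$
The products $\sigma_i'\sigma_j$ vanish because $\chi_1\chi_2=0$.

Let $\phi_j\ge0$ be smooth, nonzero and supported where $\chi_j=1$, and let $f(t)=e^{A/(1-t)}$. Define
$$v_j(t)=\int_0^tf(r)S_{t-r}\phi_j\,dr,\qquad\xi=f\sum_j\phi_je^{\imath v_{j'}}.$$
Then $v$ solves the system and is unbounded.

Fix a small $\delta>0$ and let $t\ge1/2$. In the integral for $\partial_xv_j$, keep only the times with $\delta(1-t)/2\le t-r\le\delta(1-t)$. For large $A$, (19) gives $|\partial_xv_j|\gtrsim f^{1-2\delta}$ on $O_{j'}$, while all derivatives of $v_j$ are $O(f)$ there. Two integrations by parts give $|\langle\xi_t,\phi\rangle|\lesssim f^{-1+8\delta}\|\phi\|_{W^{2,1}}$. Interpolating with $|\xi_t|\lesssim f$, we get $\|\xi_t\|_{C^{-s}}\lesssim f^{1-s(1-4\delta)}$, which is bounded for small $\delta$. $\square$

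Since $\sigma_i'\sigma_j=0$, the choice of a second-order lift of the signal has no effect on this equation.

5.2. *The Gaussian system.* We now take a single noise with covariance (2), where

$$0<\nu<\frac12,\qquad\max\Big(\frac12-\nu,\ \frac38-\frac\nu4\Big)<H<\frac{1-\nu}2. \tag{20}$$

The interval for $H$ is nonempty for every such $\nu$. Its upper endpoint is the threshold of Corollary 4.4.

THEOREM 5.2. *Assume (20). There exist $\sigma\in C_b^\infty(\mathbb R^8;\mathbb R^8)$, deterministic smooth initial conditions $(u_0^L)_{L\ge2}$, a constant $C$ and an almost surely finite random variable $L_0$ with the following property. For each $L$, on the event $\{L\ge L_0\}$, there is a time $T_*\in(0,C/\log L]$ such that:*

(a) *the solutions of (4) with $b=0$, started at $u_0^L$, converge in probability to a limit $u$, locally uniformly on $[0,T_*)\times\mathbb T$;*

(b) *$\|u(t)\|_\infty\to\infty$ as $t\uparrow T_*$.*

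*In particular, the probability of explosion tends to one as $L\to\infty$.*

Set $\alpha=1-2\nu$, $\beta=\beta_0=2H+\nu-1/2$ and $q=2-2\beta$. By (20), we have $H<1/2$ and $1<q<2$, and we can fix $\kappa$ with $1/2-H<\kappa<\min(\nu,\beta/2)$. Section 2 therefore applies.

Let $\tau:\mathbb C\to\mathbb C$ be smooth and compactly supported, with $\tau(y)=y$ for $|y|\le1$. Besides $w$, the unknowns are $y_1,y_2\in\mathbb C$ and $v_1,v_2\in\mathbb R$. The system is

$$\begin{aligned}
\partial_ty_j&=\Delta y_j+\chi_je^{\imath v_{j'}}\xi, & y_j(0)&=0,\\
\partial_tv_j&=\Delta v_j+\chi_j\operatorname{Re}\big(e^{-\imath v_{j'}}\tau(y_j)\big)\xi,\qquad & v_j(0,x)&=L\cos2\pi(x-x_j).
\end{aligned}$$

Put $Y(a)=K(a\xi)$ and $Z(a,a')=K(a\xi Y(a')-c\,aa')$. Because $\chi_1\chi_2=0$, equation (4) takes the following form as long as $|y_1|,|y_2|\le1$:

$$y_j=Y(A_j),\qquad v_j=S_tv_j(0)+\operatorname{Re}Z(\bar A_j,A_j),\qquad A_j=\chi_je^{\imath v_{j'}}. \tag{21}$$

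We will solve (21), and check at the end that $y$ stays small. For an integer $k$, $C^k$ denotes the usual space on $[0,1]\times\mathbb T$.

LEMMA 5.3. *The maps $Y$ and $Z$ converge in $L^2(\Omega)$, in the norms of linear and bilinear maps from $C^5$ to the parabolic Hölder space $C^{\beta/2}$. The form $X^2(a,a')=\int Z(a,a')(1,x)\,dx$ converges in the corresponding norm.*

PROOF. For deterministic arguments, apply (7), Lemma 2.2, Lemma 2.3(ii) and (9) with $\mu=1$. By Kolmogorov's criterion, $Y(a)$ and $Z(a,a')$ converge in $L^2(\Omega;C^{\beta/2})$, with norms $O(\|a\|_{C^2})$ and $O(\|a\|_{C^2}\|a'\|_{C^2})$. General arguments can be extended periodically in time and expanded in Fourier series. The claim follows because $\sum_{\zeta\in\mathbb Z^2}\langle\zeta\rangle^{-3}<\infty$. $\square$

Unless stated otherwise, $Y$, $Z$, $X^2$ and $\mathcal T$ now denote the limits.

5.3. *The mean force and the fluctuations.* Let $\chi$ be one of the $\chi_j$, and let $A=\chi e^{\imath v}$. For real $\phi$, we claim that

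$$\operatorname{Re}X^2(\phi\bar A,A)=\int\phi\,\Phi[v]+B(\phi,v), \tag{22}$$

where
$$\begin{aligned}
\Phi[v](z)&=\chi(x)\int_0^t\!\!\int_{\mathbb T}|\gamma(t')|\,\Gamma_{t'}(x')\,Q(x')\,\chi(x-x')\big[1-\cos\big(v(z)-v(z-z')\big)\big]\,dx'dt',\\
B(\phi,v)&=\int\phi\chi\,\mathcal T\chi+\operatorname{Re}\,(X^2-EX^2)(\phi\bar A,A).
\end{aligned}$$
Indeed, $EX^2$ is the deterministic form $\int a\,\mathcal Ta'$. Moreover, $\operatorname{Re}(\bar A\,\mathcal TA)-\chi\mathcal T\chi=\Phi[v]$, because $\gamma<0$ away from the origin. The passage to the limit in this identity is justified by (8), since the bracket is $O(|z'|^2)$. Note that $\Phi[v]\ge0$.

LEMMA 5.4. *Suppose that $N\ge1$ bounds the $C^2$ norm of $v$ on $[0,t]\times O_j$. Then $\Phi[v](t,\cdot)\lesssim N^q$. If also $|\partial_xv(t,\cdot)|\ge g$ on $O_j$, where $g$ is large, $g\ge N^{2/3}$ and $g^2t\ge1$, then $\int\Phi[v](t,x)\,dx\gtrsim g^q$.*

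PROOF. By (8), $\Phi[v]\lesssim\sum_rr^{-q}(1\wedge N^2r^2)\lesssim N^q$.

For the lower bound, take $x$ near $x_j$ and put $G=|\partial_xv(t,x)|\ge g$. Restrict the integral to the region where $Gx'$ and $G^2t'$ lie in $[1/2,1]$. There $|v(z)-v(z-z')|=Gx'+O(NG^{-2})$ belongs to $[1/4,2]$. The integral of $|\gamma|\Gamma Q$ over this region is comparable to $G^{2-4H+\alpha}=G^q$. $\square$

The phases in (21) depend on the noise, so we need bounds that hold for all phases at once. Fix a smooth function $\psi$, supported in $\{1/2\le|r|\le2\}$, with $\sum_{N\in2^{\mathbb Z}}\psi(r/N)=1$ for $r\ne0$.

LEMMA 5.5. *There exist $\delta>0$ and an integer $k\ge7$, depending only on $H$ and $\nu$, and an almost surely finite $\mathcal N\ge1$, such that for all dyadic $N\ge1$ and all $\phi,v\in C^k$,*

$$|B(\phi,v)|\le\mathcal NN^{3/4}\|\phi\|_{C^k}\qquad\text{if }\|v\|_{C^k}\le N, \tag{23}$$

$$\big\|Y\big(\chi\,\psi(\partial_xv/N)\,e^{\imath v}\big)\big\|_\infty\le\mathcal NN^{-\delta}\qquad\text{if }\|v\|_{C^k}\le N^{1+\delta}. \tag{24}$$

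PROOF. Choose $\delta>0$ with $5\delta\le\nu-\kappa$ and $8\delta\le\beta$.

*Step 1: Deterministic arguments.* In (23), let $\|\phi\|_{C^k}\le1$. The first term of $B$ is bounded. Since $[A]_1\lesssim N^\kappa$, Lemma 2.2 shows that the second term has $L^2(\Omega)$ norm $\lesssim N^{2\kappa}\le N^{1/2}$. It lies in the second chaos, so its modulus exceeds $N^{3/4}$ with probability at most $C\exp(-N^{1/4}/C)$.

In (24), fix a point $(t,x)$ and split the integral into shells as in Lemma 2.2. The shells with $r^2\le1/N$ contribute $O(N^{\delta-\beta/2})$ to the $L^2(\Omega)$ norm. On any other shell, the integrand at time $s$ has the form $F_s=he^{\imath v}$, where
$$\|h\|_{L^2}\lesssim r^{-1/2},\qquad\|\partial_xh\|_{L^2}\lesssim r^{-3/2}N^\delta,$$
and $|\partial_xv|\ge N/2$ on the support of $h$. One integration by parts gives $\|F_s\|_{H^{-1}}\lesssim r^{-3/2}N^{\delta-1}$. By interpolation,
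$$\|F_s\|_Q=\|F_s\|_{H^{-\nu}}\lesssim r^{-1/2-\nu}N^{\delta-\nu}.$$
The same argument bounds $\partial_sF_s$, with an extra factor $N^{1+\delta}$. By Lemma 2.1, the shell contributes at most a multiple of
$$r^{2H-1/2-\nu}N^{\delta-\nu}(r^2N^{1+\delta})^\kappa\lesssim r^{1/2-\nu}N^{\kappa-\nu+2\delta}.$$
Altogether, this Gaussian variable has norm $\lesssim N^{-3\delta}$. Its modulus exceeds $N^{-\delta}$ with probability at most $C\exp(-N^{4\delta}/C)$.

*Step 2: Uniformity.* By Lemma 5.3, both expressions are Lipschitz in $(\phi,v)$ for the $C^6$ norm, and the second is Hölder continuous in $(t,x)$. The constants are bounded by a finite random variable times a power of $N$ which does not depend on $k$. It is therefore enough to control the expressions on nets of mesh $N^{-C_0}$, with $C_0$ independent of $k$.

The unit ball of $C^k$ in two variables has an $r$-net in $C^6$ with at most $\exp(Cr^{-2/(k-6)})$ elements [14]. For large $k$, our nets thus have at most $\exp(CN^\delta)$ elements. Since $\delta<1/4$, a union bound and the Borel–Cantelli lemma finish the proof. $\square$

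5.4. *Proof of Theorem 5.2.* Choose $\varepsilon\in(0,1/12)$ so that
$$q(1-4\varepsilon)\ge1+2\varepsilon,\qquad(1-4\varepsilon)^{-1}<1+\delta,$$
and then choose $O_j$ and $\chi_j$ as in Section 5.1. Below, "$L$ large" means larger than a function of $\mathcal N$, and this defines $L_0$. Constants in $\lesssim$ remain deterministic.

*Step 1: A closed equation for the phases.* Let $V$ be the pair formed by $v_1$ restricted to $O_2$ and $v_2$ restricted to $O_1$. By (21), $V$ determines the whole solution, and for $x\in O_{j'}$,

$$v_j(z)=S_tv_j(0)(x)+\operatorname{Re}X^2\big(\Gamma(z-\cdot)\bar A_j,A_j\big). \tag{25}$$

Write this as $V=V_0+\Psi(V)$, and let $\|V\|_t$ be the $C^k$ norm up to time $t$. Functions on $[0,t]\times O_j$ extend linearly to $[0,1]\times\mathbb T$ with comparable $C^k$ norm, uniformly in $t$. Moreover, $X^2(a,a')$ depends on $a'$ only up to the last time in the support of $a$.

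Let $l$ be a multi-index of order at most $k$, and view $\partial^l\Gamma(z-\cdot)$ as a smooth function of $(s,x')\in[0,1]\times O_j$. Split it by a partition of unity in the variable $1/(t-s)$, subordinate to the intervals $(i-1,i+1)$, $i\ge1$. The $i$th piece vanishes after time $s_i=t-1/(i+1)$. By (19), its $C^k$ norm is $\lesssim i^{-2}e(t-s_i)$. Lemma 5.3 now gives
$$\begin{aligned}
\|\Psi(V)\|_t&\le\sup_{s<t}e(t-s)\,\Lambda(\|V\|_s),\\
\|\Psi(V)-\Psi(\tilde V)\|_t&\le\sup_{s<t}e(t-s)\,\Lambda(\|V\|_s+\|\tilde V\|_s)\,\|V-\tilde V\|_s,
\end{aligned}$$
where $\Lambda$ is a fixed polynomial multiplied by the norm of $X^2$.

Since $e(h)\to0$ as $h\to0$, the contraction principle starts a solution, and extends any bounded solution by a time depending only on its bound and on $\Lambda$. We obtain a unique maximal solution on an interval $[0,T_*)$ with $T_*>0$. If $T_*<1$, then $\|V\|_t\to\infty$ as $t\uparrow T_*$.

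The same estimates hold for $\ell>0$, and for the difference between the regularized form $X^2$ and its limit. Multiplying them by $e^{-pt}$ with $p$ large absorbs the Lipschitz term, because $\sup_he(h)e^{-ph}\to0$. Hence the regularized phases converge to $V$ on each $[0,t]$ with $t<T_*$, along any subsequence on which the operators of Lemma 5.3 converge almost surely. By that lemma, the solutions of (21) converge in probability, locally uniformly on $[0,T_*)\times\mathbb T$.

*Step 2: Upper and lower bounds.* For $t<T_*$, define
$$N_j(t)=\|v_j\|_{C^k([0,t]\times O_{j'})},\qquad g_j(t)=\min_{x\in O_{j'}}(-1)^j\partial_xv_j(t,x).$$
Let $\varphi_j(t)=\int\Phi[v_{j'}](t,x)\,dx$, where $\Phi$ is built with $\chi_j$. Define the nondecreasing functions
$$m_j(t)=L+\int_0^te(t-s)^{1+\varepsilon}\varphi_j(s)\,ds,\qquad M_j(t)=L+\int_0^te(t-s)\varphi_j(s)\,ds,$$
and $\mathcal E_j(t)=\sup_{s<t}e(t-s)N_{j'}(s)^{3/4}$.

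Differentiate (25) and insert (22). We use (19) and $\Phi\ge0$ for the mean term, and we apply (23) to each piece from Step 1. This gives

$$N_j\lesssim M_j+\mathcal N\mathcal E_j,\qquad g_j\ge C^{-1}m_j-C\mathcal N\mathcal E_j. \tag{26}$$

Also $N_j\ge N_j(0)\gtrsim L$. For $t\le1/L$, the first bound and Lemma 5.4 give $N_j\lesssim L+e(1/L)\mathcal NN_{j'}^2$. By continuity, $N_j\lesssim L$ on this initial interval when $L$ is large. In particular $T_*>1/L$.

*Step 3: The slope does not degenerate.* We claim that, for $L$ large,

$$g_j\ge N_j^{1-4\varepsilon}\qquad\text{on }[0,T_*),\quad j=1,2. \tag{27}$$

The inequality is strict at time zero. Suppose that it holds on $[0,t]$. For $1/L\le s\le t$, Lemma 5.4 gives $\varphi_j(s)\gtrsim N_{j'}(s)^{1+2\varepsilon}$. Since $N_{j'}$ is nondecreasing and $\int_0^he(r)^{1+\varepsilon}dr\gtrsim e(h)^{1+2\varepsilon}$, we get

$$m_j(t)\gtrsim\big[e(t-s)N_{j'}(s)\big]^{1+2\varepsilon},\qquad1/L\le s<t. \tag{28}$$

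Therefore $\mathcal E_j\lesssim L^{3/4}+m_j^{1/(1+2\varepsilon)}$. As $m_j\ge L$, the error terms in (26) can be absorbed for $L$ large, and
$$g_j\gtrsim m_j,\qquad N_j\lesssim M_j.$$

It remains to compare $m_j$ with $M_j$. Lemma 5.4 and $q<2$ give $M_j\le L+\int_0^t\varphi_j\lesssim M_{j'}^2$. Using this twice, together with Hölder's inequality, we obtain
$$M_j^{1+\varepsilon}\le m_j\Big(L+\int_0^t\varphi_j\Big)^\varepsilon\lesssim m_jM_j^{4\varepsilon}.$$
Hence $g_j\gtrsim N_j^{1-3\varepsilon}$, which makes (27) strict at time $t$ for $L$ large. The claim follows by continuity.

*Step 4: Explosion.* Put $m=\min(m_1,m_2)$. Since $N_j\ge g_j\gtrsim m$, inequality (28) yields
$$m(t+h)\gtrsim e(h)^2m(t)^{1+2\varepsilon}\qquad\text{for }1/L\le t<t+h<T_*.$$
With $h=4a_0/(\varepsilon\log m(t))$ and $L$ large, this gives $m(t+h)\ge m(t)^{1+\varepsilon}$. Iterate from $t=1/L$. The values of $\log m$ grow geometrically, so the time steps sum to at most $C/\log L$. Since $m$ is finite before $T_*$, it follows that $T_*\le C/\log L<1$.

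By Step 1, some $N_j$ tends to infinity at $T_*$. By (27), so does $g_j$. The oscillation of $v_j(t)$ on $O_{j'}$ is at least $g_j(t)|O_{j'}|$, and therefore $\|v_j(t)\|_\infty\to\infty$.

*Step 5: The cutoff $\tau$ is never active.* Fix $t<T_*$. On $[0,t]$, write
$$A_j=\sum_NA_{j,N},\qquad A_{j,N}=\chi_j\,\psi(\partial_xv_{j'}/N)\,e^{\imath v_{j'}}.$$
Only dyadic $N\gtrsim L$ occur, since $g_{j'}\gtrsim L$. For a nonzero term, let $t_N\le t$ be the last time at which $g_{j'}\le2N$. By (27), the restriction of $v_{j'}$ to $[0,t_N]\times O_j$ has an extension with $C^k$ norm at most $N^{1+\delta}$.

Thus (24) gives $|Y(A_{j,N})|\le\mathcal NN^{-\delta}$ up to time $t_N$. After that time $A_{j,N}$ vanishes, so $Y(A_{j,N})$ evolves by the heat semigroup and the bound persists. Summing over $N$, we obtain $|y_j|\lesssim\mathcal NL^{-\delta}$, which is less than $1/2$ for $L$ large.

By the convergence in Step 1, the regularized solutions of (21) satisfy $|y_j|<1$ on $[0,t]$ for small $\ell$, along the subsequences used there. They therefore coincide with the solutions of (4) on $[0,t]$. This proves (a) and (b). $\square$

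REMARK 5.6. Adding a constant to $c_\ell$ only changes the bounded term in $B$, so the explosion cannot be removed by a finite change of the renormalization constant.

REMARK 5.7. Our results do not decide the critical line $2H+\nu=1$, or the values of $H$ below the interval (20). They also leave aside spatially white noise with $H<1/2$. In that case $Q$ is a Dirac mass, and the mean force in (22) does not see the slope.
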